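# The K(π,1) theorem for Tits cone intersections, and stability conditions for threefold flops

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the restriction of any Coxeter arrangement to any flat meeting the open Tits cone has aspherical complexified complement. These restrictions are the arrangements of the Brink–Howlett groupoids, and in general they are not reflection arrangements. The same argument shows that the affine pure braid group of any threefold flopping contraction acts faithfully on its derived category, and that the Hirano–Wemyss stability manifold is contractible.

## 1. Introduction

Heckenberger and Yamane [HY] showed that the symmetry object of a generalized root system is a groupoid with a Coxeter presentation, and proved Matsumoto's theorem for it. Geometrically, such a root system is a simplicial hyperplane arrangement in a convex cone [CMW]. The braid relations, without the quadratic ones, present the fundamental groupoid of the complexified complement. The K(π,1) problem asks whether this complement is a classifying space. We solve it for a main source of infinite Coxeter groupoids, the restrictions of Coxeter arrangements.

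Let $(W,S)$ be a Coxeter system with $S$ finite, and let $A$ be its Artin group. Put $E=\bigoplus_{s\in S}\mathbb R\alpha_s$, with form $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$. Let $\mathcal T\subset E^*$ be the interior of the Tits cone. A subset $J\subseteq S$ is *spherical* if $W_J$ is finite. For such $J$ put

$$L=\{x\in E^*: x(\alpha_j)=0\text{ for }j\in J\},\qquad \Omega=L\cap\mathcal T,\qquad \mathcal M_J=(\Omega+iL)\setminus\bigcup_{H\not\supseteq L}H_{\mathbb C},$$

where $H$ runs over the reflection hyperplanes. Every intersection of reflection hyperplanes that meets $\mathcal T$ is a $W$-translate of such an $L$.

The arrangement induced on $\Omega$ is the *Tits cone intersection* of Iyama and Wemyss [IW]. Its symmetry object is the groupoid of Brink and Howlett [BH]. When $W$ is an affine Weyl group, it is an affine simplicial arrangement carrying a root system in the sense of [HY]; see [CMW].

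**Theorem A.** *For every $(W,S)$ and every spherical $J$, the space $\mathcal M_J$ is aspherical. The natural homomorphism $\pi_1(\mathcal M_J)\to A$, defined in §2, is injective.*

Now let $\mathcal X\to\operatorname{Spec}\mathsf R$ be a threefold flopping contraction, where $\mathsf R$ is complete local and $\mathcal X$ has at worst Gorenstein terminal singularities. Let $\mathscr D\subset D^b(\operatorname{coh}\mathcal X)$ consist of the complexes supported on the exceptional fibre. The contraction determines an affine Tits cone intersection $\mathcal H^{\rm aff}\subset\mathbb R^n$. Hirano and Wemyss [HW] proved that the distinguished component $\operatorname{Stab}^\circ_n\mathscr D$ of normalized stability conditions is a regular covering of $\mathbb C^n\setminus\mathcal H^{\rm aff}_{\mathbb C}$.

**Theorem B.** *For every such contraction, the action of $\pi_1(\mathbb C^n\setminus\mathcal H^{\rm aff}_{\mathbb C})$ on $\mathscr D$ by mutation functors is faithful, and $\operatorname{Stab}^\circ_n\mathscr D$ is contractible.*

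**Previous results.**

- For finite $W$, asphericity of $\mathcal M_J$ is Deligne's theorem [De].
- For $J=\emptyset$ it is the K(π,1) conjecture for Artin groups. Charney and Davis [CD] proved large cases, Paolini and Salvetti [PS] proved the affine case, and a September 2026 preprint of OpenAI [OA] proves it in general.
- The case $J\ne\emptyset$ is not a formal consequence. Even for finite arrangements, it is open whether asphericity passes to restrictions [Mü, Problem 1.5]. Some non-Coxeter affine arrangements were treated by Goldman and Huang [GH].
- For flops, [HW] proves contractibility for the smaller category governed by the finite arrangement. The affine faithfulness in Theorem B was known in special cases, notably in type A (see [IUU]). The general case is recorded as an expectation in [HH].

**Method and credit.** From [OA] we take the idea of filtering spherical residues by harmonic extensions of dimension vectors of a framed object, and of finishing by connectedness. We also use the top-degree test of Brav and Thomas [BT], the module polytopes of [BKT], and an ordering of apartments in the spirit of [De].

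The new part is the local analysis in §5. It needs no reflection symmetry of the arrangement: orthogonal projection onto a wall takes the place of reflection in it. It involves only the top cohomology module, and it replaces both algebraic estimates of [OA]. No result of [OA] is used. Theorem A rests on published results only. Theorem B also uses the description of flops in [HW] and in the memoir [IW].

We do not settle the K(π,1) problem for arbitrary Coxeter groupoids. Section 8 shows that it fails for general simplicial arrangements in convex cones.

## 2. Residues

Write $\sigma_w\in A$ for the positive lift of $w\in W$. For spherical $T$, let $w_T$ be the longest element of $W_T$, let $\Delta_T=\sigma_{w_T}$, and let $A_T=\langle\sigma_t:t\in T\rangle$. The span $E_T$ of the $\alpha_t$, $t\in T$, is Euclidean. The inverse of its Gram matrix is nonnegative, and is positive on each connected component of the diagram of $T$.

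Chambers, panels and faces refer to the arrangement in $\Omega$. Each face is a face of the Coxeter complex, so it has a spherical *type* $T$: it is a translate of the standard face with stabilizer $W_T$. The faces of $\Omega$ in its closure correspond to the spherical sets $T'\supseteq T$. The type of a chamber $C$ is written $J_C$. Let $C_0$ be the standard chamber, of type $J$.

The Salvetti complex is a regular cell complex homotopy equivalent to $\mathcal M_J$ [Sa; Pa, §3]. Its cells are the pairs $(F,C)$ with $F$ a face of the chamber $C$. Its vertices are the chambers, and each panel gives two oppositely directed edges. Each 2-cell is bounded by two minimal galleries with the same ends.

Let $G$ be the vertex set of the universal cover, and fix $g_0\in G$ over $C_0$. For $g$ over $C$ put $J_g=J_C$.

For a face $F$, the cells $(F',C)$ with $F\subseteq\overline{F'}$ form the Salvetti complex of the finite simplicial arrangement at $F$. Forgetting the other hyperplanes shows that this subcomplex is $\pi_1$-injective. A component of its preimage in the universal cover is a *residue*. Its type is the type of $F$, and we identify it with its vertex set.

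Deligne's results [De] give the following for every residue $R$.

- **(D1)** $R$ is contractible. Directed paths order its vertices as a graded lattice, whose cover relations are the edges.
- **(D2)** Lifting the minimal galleries that start at $g$ identifies the chambers at $F$ with an interval $[g,g^*]$. The map $g\mapsto g^*$ is an order automorphism of $R$. If $R$ is not a point, $g$ is the meet of the lower covers of $g^*$.

A subresidue $R'\subseteq R$ is an order-convex sublattice. Indeed, count the crossings of a hyperplane along a path, with backward edges counted negatively. This count depends only on the ends of the path. So a directed path with both ends in $R'$ crosses only hyperplanes of $R'$, and stays in $R'$. By (D1), any two vertices of $R'$ have upper and lower bounds in $R'$. Hence their meet and join lie in $R'$.

Let $\mathcal R$ be the poset of residues under inclusion. Send each cell to the smallest residue containing it. By (D1) and Quillen's fibre lemma,

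$$\widetilde{\mathcal M_J}\simeq|\mathcal R|.\tag{1}$$

For each chamber $C$, exactly one Coxeter chamber has $C$ as a face and lies on the positive side of every hyperplane containing $L$. Let $w_C\in W$ be the corresponding element. The hyperplanes separating $w_C$ from $w_{C'}$ are those whose traces separate $C$ from $C'$. Hence the lengths of the elements $w_C^{-1}w_{C'}$ add along minimal galleries.

There is therefore a unique map $\beta:G\to A$ with $\beta(g_0)=1$ and

$$\beta(g')=\beta(g)\,\sigma_{w_C^{-1}w_{C'}}$$

for each edge $g\to g'$ over $C\to C'$. The homomorphism in Theorem A is $\gamma\mapsto\beta(\gamma g_0)$.

The element $w_C^{-1}w_{C'}$ carries the simple roots of $J_{C'}$ to those of $J_C$. For opposite chambers at a face of type $T$, comparison of inversion sets shows that it equals $w_{J_C}w_T$. Thus, for $g$ in a residue $R$ of type $T$,

$$\beta(g)^{-1}A_J\beta(g)=A_{J_g},\qquad \beta(R)\subseteq\beta(g)A_T,\qquad \beta(g^*)=\beta(g)\Delta_{J_g}^{-1}\Delta_T.\tag{2}$$

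## 3. Modules

### Unfolding

We use a standard unfolding, as in [Cr, HL]. Let $B=\prod_e\{1,\dots,m_e-1\}$, where $e$ runs over the pairs in $S$ with $4\le m_e<\infty$. For $b\in B$ put $\omega_b=\prod_e\sin(b_e\pi/m_e)>0$. For $s\ne t$, join the vertices $(s,b)$ and $(t,b')$ of $S\times B$ by

- one edge if $m_{st}=3$ and $b=b'$;
- two edges if $m_{st}=\infty$ and $b=b'$;
- one edge if $4\le m_{st}<\infty$ and $b,b'$ differ only in the coordinate $\{s,t\}$, by $\pm1$.

Let $Q$ be any finite connected non-Dynkin graph without loops that contains this graph as a full subgraph. Its remaining vertices are called *extra*. A vertex is *over* $T\subseteq S$ if it lies in $T\times B$.

Send $s$ to the product of the commuting simple reflections at the vertices over $s$. For finite $m_{st}$, the graph over $\{s,t\}$ is a disjoint union of diagrams $A_{m_{st}-1}$. Both alternating products of $m_{st}$ factors are reduced words for its longest element. We obtain homomorphisms from $W$ and $A$ to the Coxeter and Artin groups of $Q$.

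The map $\alpha_{(s,b)}\mapsto\omega_b\alpha_s$ is $W$-equivariant. So if $w\alpha_s$ is a positive root, then so is each $w\alpha_{(s,b)}$. Hence reduced words go to reduced words.

### Preprojective algebras

Let $\Pi$ be the completed preprojective algebra of $Q$ over $\mathbb C$, with idempotents $e_i$ and simple right modules $\mathsf S_i$. Put $I_i=\Pi(1-e_i)\Pi$, and let $a_{ij}$ be the number of edges between $i$ and $j$. We use two known facts.

- **(P1)** [CB; BIRS] For finite-dimensional modules, $\operatorname{Ext}^2(N,M)\cong\operatorname{Hom}(M,N)^*$, and
$$k_i(M):=2\dim Me_i-\sum_ja_{ij}\dim Me_j=\dim\operatorname{Hom}(M,\mathsf S_i)+\dim\operatorname{Hom}(\mathsf S_i,M)-\dim\operatorname{Ext}^1(M,\mathsf S_i).$$
- **(P2)** [IR; BIRS] For a reduced word $w=s_{i_1}\cdots s_{i_r}$, the ideal $I_w=I_{i_1}\cdots I_{i_r}$ depends only on $w$, and is the derived tensor product of its factors. On either side it is a tilting module of projective dimension at most one, with endomorphism ring $\Pi$. The quotient $\Pi/I_w$ is finite-dimensional and supported on $i_1,\dots,i_r$. The functor $-\otimes^{\mathbf L}I_i$ acts on dimension vectors by the simple reflection at $i$.

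Let $\mathcal D$ be the derived category of complexes whose cohomology modules are finite-dimensional and vanish in large degrees. Then $A$ acts on the right on isomorphism classes of objects of $\mathcal D$, by $Z\sigma_w=Z\otimes^{\mathbf L}I_w$.

**Lemma 3.1.** *Let $Z\in\mathcal D^{\le l}$, let $T$ be spherical, and let $w\in W_T$.*

1. *$Z\sigma_w\in\mathcal D^{\le l}$ and $H^l(Z\sigma_w)=H^l(Z)\otimes I_w$. The group $A_T$ does not change the dimensions of cohomology at vertices not over $T$.*
2. *$Z\Delta_T^{-1}\in\mathcal D^{\le l}$ if and only if $H^l(Z)$ has no simple quotient over $T$.*
3. *$Z\otimes^{\mathbf L}I_i\cong Z$ if and only if $\mathbf R\!\operatorname{Hom}(Z,\mathsf S_i)=0$.*
4. *Every finite-dimensional module $M$ has a submodule $N$, supported over $T$, such that $(M/N)\sigma_w\cong M\otimes I_w$.*

*Proof.* (1) This follows from right exactness, and from $I_we_j=\Pi e_j$ for $j$ not over $T$.

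For the next two parts, note that $I_i=I_i^2$ annihilates $\mathsf S_i$, so $\mathsf S_i\otimes I_i=0$. Dimension vectors then give $\mathsf S_i\otimes^{\mathbf L}I_i\cong\mathsf S_i[1]$.

(2) Suppose $Z\Delta_T^{-1}\in\mathcal D^{\le l}$. Each vertex $i$ over $T$ ends some reduced word for the image of $w_T$. So $Z\cong Z'\otimes^{\mathbf L}I_i$ with $Z'\in\mathcal D^{\le l}$, and

$$\operatorname{Hom}(H^lZ,\mathsf S_i)=\operatorname{Hom}(Z',\mathsf S_i[-l-1])=0.$$

Conversely, $Z\Delta_T^{-1}=\mathbf R\!\operatorname{Hom}(I_{w_T},Z)$ lies in $\mathcal D^{\le l+1}$. Its cohomology in degree $l+1$ is

$$\operatorname{Ext}^1(I_{w_T},H^lZ)=\operatorname{Ext}^2(\Pi/I_{w_T},H^lZ)=\operatorname{Hom}(H^lZ,\Pi/I_{w_T})^*.$$

This vanishes if $H^lZ$ has no simple quotient over $T$.

(3) If $Z$ is fixed, then $\operatorname{Hom}(Z,\mathsf S_i[k])$ is independent of $k$, and it vanishes for $k<-l$. Conversely, the cone of $Z\otimes^{\mathbf L}I_i\to Z$ is $Z\otimes^{\mathbf L}\Pi/I_i$, whose dual is $\mathbf R\!\operatorname{Hom}(Z,\mathsf S_i)$.

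(4) Apply $\sigma_w^{-1}$ to the triangle $\operatorname{Tor}_1(M,I_w)[1]\to M\sigma_w\to M\otimes I_w$. The outer terms now lie in degrees $[-1,0]$ and $[0,1]$. By the long exact sequence both are modules, so we obtain $0\to N\to M\to M/N\to0$. By (1), $N$ is supported over $T$. ∎

For a finite-dimensional module $M$ put

$$d_s(M)=\sum_b\omega_b\dim Me_{(s,b)},\qquad d(M)=\sum_sd_s(M)\alpha_s\in E.$$

The choice of weights gives

$$\sum_b\omega_b\,k_{(s,b)}(M)=(d(M),\alpha_s)-\lambda_s,\tag{3}$$

where $\lambda_s\ge0$ depends only on the dimensions of $M$ at the extra vertices, and vanishes if these do.

## 4. Heights

Fix $Y\in\mathcal D^{\le0}$ whose isomorphism class is fixed by $A_J$. We will make two different choices of $Y$, in §6 and §7. Put $Y_g=Y\beta(g)$. By (2), $Y_g$ is fixed by $A_{J_g}$. So in a residue of type $T$,

$$Y_{g^*}\cong Y_g\Delta_T.\tag{4}$$

The sets $X_l=\{g:Y_g\in\mathcal D^{\le l}\}$, for $l\ge0$, exhaust $G$. In this section and the next, fix $l$ and write $X=X_l$ and $M_g=H^l(Y_g)$.

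**Lemma 4.1.** *If $g^-\to g$ is an edge through a panel of type $T'$ and $g^-\in X$, then $g\in X$ and $M_g$ has no simple quotient over $T'$. For every residue $R$, the set $X\cap R$ is closed under meets.*

*Proof.* The first assertion follows from (4) and Lemma 3.1(1),(2).

Suppose that $g$ has two lower covers in $X\cap R$, through panels of types $T_1\ne T_2$. Then $M_g$ has no simple quotient over $T_1\cup T_2$. The meet $k$ of the two lower covers satisfies $k^*=g$ in the residue of type $T_1\cup T_2$. So $k\in X$, by (4) and Lemma 3.1(2).

Now let $a,b\in X\cap R$. We have just shown that descent along edges in the finite set $X\cap[a\wedge b,a\vee b]$ is locally confluent. Every element of this set is reached by descent from $a\vee b$. By Newman's diamond lemma the set has a least element, which must be $a\wedge b$. ∎

The numbers $\lambda_s$ in (3) are the same for all the modules $M_g$, and they vanish if $l>0$. For $u=\sum u_s\alpha_s\in E$ put

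$$\kappa_s(u)=(u,\alpha_s)-\lambda_s.$$

Let $R$ be a residue of type $T$ that meets $X$. For $s\notin T$, the number $d_s(M_g)$ is constant on $R$. Define $u^R\in E$ and the *height* $h(R)$ by

$$u^R_s=d_s(M_g)\quad(s\notin T),\qquad \kappa_t(u^R)=0\quad(t\in T),\qquad h(R)=\sum_su^R_s.$$

The vector $u^R$ exists, is unique, and is nonnegative, because the inverse Gram matrix of $T$ is nonnegative.

The height is determined by $T$ and by the coordinates outside $T$. These coordinates are at most $h(R)$, and are nonnegative integer combinations of the $\omega_b$. So **only finitely many heights lie below any given bound.**

Let $\rho^T\in E_T$ satisfy $(\rho^T,\alpha_t)=1$ for $t\in T$. Its coefficients $\rho^T_t$ are positive. If $R'\subseteq R$ has type $T'$ and meets $X$, then $u^{R'}-u^R\in E_T$, and

$$h(R')-h(R)=(u^{R'}-u^R,\rho^T)=\sum_{t\in T\setminus T'}\rho^T_t\,\kappa_t(u^{R'}).\tag{5}$$

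Finally, for $l>0$,

$$h(R)=0\iff R\text{ meets }X_{l-1}.\tag{6}$$

Indeed, let $h(R)=0$ and $g\in X\cap R$. Then $M_{g^*}$ is supported over $T$ and has no simple quotient over $T$. So it is zero, and $g^*\in X_{l-1}$. The converse is clear.

## 5. The local analysis

We use the following elementary fact several times.

**(L)** If $\varphi$ is linear on the simplices of a simplicial complex, then each of the sets $\{\varphi<0\}$ and $\{\varphi\ge0\}$ deformation retracts onto the full subcomplex spanned by the vertices it contains.

The retraction shrinks the barycentric coordinates of the other vertices to zero. It preserves every subcomplex.

Fix a residue $R$ of type $T$ meeting $X$, and write $u=u^R$. To each subresidue $R'$ of type $T'$ meeting $X$, attach a copy of the simplicial cone

$$\{\theta\in E_T:\ (\theta,\alpha_t)\ge0\text{ for }t\in T,\ \ (\theta,\alpha_t)=0\text{ for }t\in T'\}.$$

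If $R'\subseteq R''$, identify the cone of $R''$ with the corresponding face of the cone of $R'$. Call the resulting complex $\Theta$. Its apex $0$ is the cone of $R$. Define $f:\Theta\to\mathbb R$ on the cone of $R'$ by

$$f(\theta)=(d(M_g)-u,\theta)=\sum_{t\in T\setminus T'}\bigl(d_t(M_g)-u_t\bigr)(\theta,\alpha_t),\qquad g\in X\cap R'.$$

The last expression shows that this is independent of $g$ and compatible with the gluing.

The point $\rho^T-\rho^{T'}$ lies in the relative interior of the cone of $R'$. Since $u^{R'}-u$ is orthogonal to $E_{T'}$, formula (5) shows that $f$ takes the value $h(R')-h(R)$ there. Use these points as barycentres. Then (L) gives

$$\{f<0\}\ \simeq\ \bigl|\{R'\subsetneq R:\ R'\text{ meets }X,\ h(R')<h(R)\}\bigr|.\tag{7}$$

Call $R$ *semistable* if $f\ge0$. Equivalently,

$$d_t(M_g)\ge u_t\qquad\text{for all }g\in X\cap R\text{ and }t\in T\setminus J_g.\tag{8}$$

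For $g\in X\cap R$, the *apartment* $\Sigma_g\subseteq\Theta$ is the union of the cones of the vertices in $[g,g^*]$. By (D2), we may identify it with the Euclidean space

$$\Sigma_g=\{x\in E_T:(x,\alpha_j)=0\text{ for }j\in J_g\}.$$

Explicitly, if $g$ and $g'\in[g,g^*]$ lie over $C$ and $C'$, a point $\theta$ of the cone of $g'$ becomes $w\theta$, where $w=w_C^{-1}w_{C'}$.

**Lemma 5.1.** *For $x\in\Sigma_g$,*

$$f(x)=\max_N\,(d(M_g/N)-u,\,x),$$

*where $N$ runs over the submodules of $M_g$ supported over $T$. In particular, $f$ is convex on each apartment.*

*Proof.* Write $x=w\theta$ as above, so that $M_{g'}=M_g\otimes I_w$. Let $M'=M_g/N$. By (3) and (P2), the action of $\sigma_w$ transforms the vector $d(M')-u\in E_T$ by $w^{-1}$. Thus

$$w^{-1}(d(M')-u)=d(M'\otimes I_w)-d(\operatorname{Tor}_1(M',I_w))-u.$$

The module $M'\otimes I_w$ is a quotient of $M_{g'}$. So the right side is coordinatewise at most $d(M_{g'})-u$, and both vectors lie in $E_T$. Pairing with $\theta$ gives $(d(M')-u,x)\le f(x)$. Equality holds for the submodule in Lemma 3.1(4). ∎

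Consider an edge $g^-\to g$ in $X\cap R$, through a panel of type $T'=J_g\cup\{s\}$. It determines a wall and a half-space in $\Sigma_g$:

$$H=\{x:(x,\alpha_s)=0\},\qquad H^+=\{x:(x,\alpha_s)\ge0\}.$$

The half-space $H^+$ is the union of the cones of the vertices in $[g,(g^-)^*]$. In particular, $H^+\subseteq\Sigma_{g^-}$.

Let $\Gamma$ be the connected component of $T'$ containing $s$. Let $n\in\Sigma_g$ be the unit normal to $H$ pointing out of $H^+$. It lies in $E_{T'}$ and is orthogonal to $E_{J_g}$. Therefore

$$n=-\sum_{t\in\Gamma}c_t\alpha_t,\qquad\text{with all }c_t>0.$$

**Lemma 5.2 (projection lemma).** *In this situation:*

1. *$f(y+\tau n)\ge f(y)$ for all $y\in H$ and $\tau\ge0$.*
2. *If $f(n)=0$, then $f$ is linear on a subspace $P\subseteq\Sigma_g$ containing $n$. One can take $\dim P\ge2$, unless $\Gamma$ is a connected component of $T$.*

*Proof.* Let $M'=M_g/N$ be a quotient as in Lemma 5.1. Let $N'$ be its largest submodule supported over $\Gamma$, and put $M''=M'/N'$.

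The module $M''$ has no simple submodule over $\Gamma$. By Lemma 4.1, it has no simple quotient over $\Gamma$ either. So (P1) and (3) give

$$(d(M'')-u,n)=\sum_{t\in\Gamma}\sum_bc_t\,\omega_b\dim\operatorname{Ext}^1(M'',\mathsf S_{(t,b)})\ \ge0.\tag{9}$$

For $y\in H$ we have $(d(M'')-u,y)=(d(M')-u,y)$, since $y$ is orthogonal to $E_\Gamma$. Choosing $M'$ to realize $f(y)$ proves (1).

Suppose that $f(n)=0$. By Lemma 5.1, all the Ext groups in (9) vanish, for every choice of $N$. Hence $N'$ is a direct summand of $M'$. Since $M'$ has no simple quotient over $\Gamma$, we get $N'=0$. Therefore $\kappa_t(d(M_g/N))=0$ for every $N$ and every $t\in\Gamma$.

Apply this to consecutive terms of a composition series of any such $N$. It follows that $N$ is supported over

$$\Gamma^\perp=\{r\in T:(\alpha_r,\alpha_t)=0\text{ for all }t\in\Gamma\}.$$

Let $P$ consist of the points of $\Sigma_g$ orthogonal to $E_{\Gamma^\perp}$. It contains $n$, and all the linear functions in Lemma 5.1 agree on it. Its dimension is $|T\setminus(J_g\cup\Gamma^\perp)|$. This set contains $s$ and every element of $T\setminus\Gamma$ adjacent to $\Gamma$. ∎

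For $o\in X\cap R$ put $\Theta_o=\bigcup_{g\ge o}\Sigma_g$. By Lemma 4.1, $\Theta$ is the directed union of the $\Theta_o$.

**Proposition 5.3.** *If $f\ge0$ on $\Sigma_o$, then $f\ge0$ on $\Theta_o$. Otherwise $\Theta_o\cap\{f<0\}$ is contractible. Consequently, if $R$ is not semistable, the poset in (7) is contractible.*

*Proof.* Add the apartments $\Sigma_g$, for $g\ge o$, in order of increasing rank of $g$. Let $g>o$, and let $H_1^+,\dots,H_r^+$ be the half-spaces given by the lower covers $g^-\ge o$ of $g$. We claim that $\Sigma_g$ meets the union of the earlier apartments exactly in $\bigcup_iH_i^+$.

Each $H_i^+$ lies in an earlier apartment. Conversely, suppose the cone of $R'$ lies in $\Sigma_g$ and in an earlier apartment $\Sigma_k$. Choose $a\in R'\cap[g,g^*]$ and $b\in R'\cap[k,k^*]$. Since $g\wedge k<g$, there is a lower cover $g^-\ge g\wedge k$ of $g$. Then

$$a\wedge b\le(g\wedge k)^*\le(g^-)^*.$$

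So $(a\wedge b)\vee g$ lies in $[g,(g^-)^*]$. It also lies between $a\wedge b$ and $a$, hence in $R'$. This proves the claim.

Suppose that $f$ is negative somewhere on $\Sigma_g$. Let $x$ be the point of least norm in the closed convex set $\Sigma_g\cap\{f\le-1\}$. Then $x$ lies in every $H_i^+$. Otherwise its orthogonal projection to $H_i$ would have smaller norm, and would stay in the set by Lemma 5.2(1).

Thus the convex set $\Sigma_g\cap\{f<0\}$ is attached to the earlier negative set along a union of convex sets with a common point. This union is nonempty and contractible. By (L), the gluing is equivalent to a gluing of simplicial subcomplexes, so it does not change the homotopy type.

The first negative set, $\Sigma_o\cap\{f<0\}$, is empty or convex. Induction and passage to directed unions finish the proof. ∎

The next result controls ties between heights.

**Proposition 5.4.** *Let $R'\subseteq R$ meet $X$, with $u^{R'}=u^R$. Then $R'$ is semistable if and only if $R$ is.*

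*Proof.* If $R$ is semistable, so is $R'$, by (8). We prove the converse by induction on $|T|$, and may assume $R'\ne R$.

Call a subresidue $R''$ *flat* if $u^{R''}=u$. Equivalently, $f$ vanishes on its cone. Call a nonzero point of $\Theta$ *good* if it lies in the relative interior of the cone of a flat semistable subresidue. Good points exist, by the hypothesis on $R'$.

Suppose that an apartment $\Sigma_g$ contains a good point $x$. By flatness and (8), $f\ge0$ on every cone containing $x$, while $f(x)=0$. By convexity, $f\ge0$ on $\Sigma_g$. The zero set $K$ of $f$ in $\Sigma_g$ is therefore a convex union of closed cones of flat residues. By induction, two comparable flat proper subresidues are either both semistable or both not. Hence:

*The good points of $\Sigma_g$ form a union of connected components of $K\setminus\{0\}$.*

Assume that $R$ is not semistable. Choose $o$ such that $\Theta_o$ contains both a good point and a point where $f<0$. Choose $g\ge o$ of least rank such that $\Sigma_g$ contains a good point $x$. Since $f\ge0$ on $\Sigma_g$, Proposition 5.3 shows that $g\ne o$.

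Take a lower cover $g^-\ge o$ of $g$, with $H$, $n$ and $\Gamma$ as above. By minimality, $H^+$ contains no good point. So $x=y+\tau n$ with $y\in H$ and $\tau>0$. Lemma 5.2(1) gives $y\in K$.

If $y\ne0$, the segment $[x,y]$ lies in $K\setminus\{0\}$. Then $y\in H^+$ is good, a contradiction.

So $y=0$ and $n$ is good. The subspace $P$ of Lemma 5.2(2) lies in $K$, because $f$ is linear and nonnegative on it. If $\dim P\ge2$, then $P\setminus\{0\}$ is connected. Then $-n\in H^+$ is good, again a contradiction.

In the remaining case, $\Gamma$ is a connected component of $T$. The local arrangement is the product of a rank one arrangement and an arrangement in $H$, so $R=\mathbb Z\times R_0$. Edges in the first factor change $\beta$ by elements of $A_\Gamma$. Edges in the second change it by elements of $A_{T\setminus\Gamma}$.

The rays through $-n$ and $n$ are the cones of the flat residues $\{k\}\times R_0$ and $\{k+1\}\times R_0$, for some $k$. For these residues, condition (8) involves only indices $t\notin\Gamma$. If $(k,r)\in X$, then $(k+1,r)\in X$. These two vertices have the same set $J_g\setminus\Gamma$, and the same numbers $d_t$ for $t\notin\Gamma$. So semistability passes from $\{k+1\}\times R_0$ to $\{k\}\times R_0$. Thus $-n$ is good, a final contradiction. ∎

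## 6. Proof of Theorem A

Now let $l$ vary. The *level* of a residue $R$ is the least $l\ge0$ such that $R$ meets $X_l$. Its *key* is the pair $(l,h(R))$, with the height computed at that level. Under the lexicographic order, the keys form a well-ordered set.

Let $R$ have level $l$. By (6), comparing its key with that of another residue meeting $X_l$ amounts to comparing their heights at level $l$. Residues not meeting $X_l$ have larger key.

Call $R$ *stationary* if, at its own level, it is semistable and $\kappa_s(u^R)\le0$ for all $s\in S$. Let $\mathcal S\subseteq\mathcal R$ be the subposet of stationary residues.

**Theorem 6.1.** *The inclusion $|\mathcal S|\to|\mathcal R|$ is a homotopy equivalence.*

*Proof.* **Step 1.** *If $R$ is stationary, then no residue comparable with $R$ has smaller key, and every residue containing $R$ with the same key is stationary.*

Subresidues cannot have smaller key, by semistability and (7). For a larger residue $R''$, formula (5) gives $h(R'')\ge h(R)$. Equality forces $\kappa_s(u^R)=0$ for every $s$ in the type of $R''$. Then $u^{R''}=u^R$, and $R''$ is stationary by Proposition 5.4.

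**Step 2.** *If $\kappa_s(u^R)>0$ for some $s$, then the poset $U(R)$ of residues strictly containing $R$, with key at most that of $R$, is contractible.*

Let $T$ be the type of $R$, and write $u=u^R$. The residues strictly containing $R$ correspond to the spherical sets $T'\supsetneq T$. The sets $T'\setminus T$ are the simplices of a finite simplicial complex. Let $\varphi$ be the function on this complex that is linear on simplices and has value $\kappa_t(u)$ at the vertex $t$.

Place the barycentre of $T'\setminus T$ at the point with coordinates proportional to the $\rho^{T'}_t$. By (5), $U(R)$ consists of the barycentres where $\varphi\ge0$. Applying (L) twice, $|U(R)|$ is homotopy equivalent to the full subcomplex on the vertices in

$$S_+=\{t\in S:\kappa_t(u)\ge0\}.$$

Note that $T\subseteq S_+$. Let $\Gamma$ be the connected component of $S_+$ containing $s$, and put $u_\Gamma=\sum_{t\in\Gamma}u_t\alpha_t$. Since $u\ge0$ and $\lambda\ge0$,

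$$(u_\Gamma,\alpha_t)\ge\kappa_t(u)\ge0\qquad(t\in\Gamma),$$

and this number is positive for $t=s$. By Perron–Frobenius, the least eigenvalue $\mu$ of the Gram matrix of $\Gamma$ has an eigenvector $z$ with positive coordinates. Then $\mu\sum_{t\in\Gamma}z_tu_t=(u_\Gamma,z)>0$. So $\mu>0$, and $\Gamma$ is spherical.

It follows that $T'\cup\{s\}$ is spherical whenever $T'\subseteq S_+$ is. The full subcomplex above is therefore a cone with apex $s$.

**Step 3.** Build $|\mathcal R|$ in order of increasing key. At each key, first add all the stationary residues. By Step 1, they span a subcomplex disjoint from what is already present. Then add the other residues with that key, in order of decreasing size of type.

Let $R$ be one of the latter. By Step 1, it has no stationary subresidue with the same key. So its link in the part already built is the join of $|U(R)|$ with the complex in (7). If $R$ is not semistable, the second factor is contractible by Proposition 5.3. If $R$ is semistable, then some $\kappa_s(u^R)$ is positive, and the first factor is contractible by Step 2.

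In both cases the link is contractible, so adding $R$ is a homotopy equivalence. Transfinite induction on the key completes the proof. ∎

Since $|\mathcal R|$ is connected, (1) gives the following.

**Corollary 6.2.** *Suppose that a stationary residue $R$ is comparable with no other residue of the same key. Then $R$ is the only stationary residue, and $\mathcal M_J$ is aspherical. Every $\gamma\in\pi_1(\mathcal M_J)$ with $Y_{\gamma g_0}\cong Y$ preserves $R$ and each $X_l$.*

For the last sentence, note that $\beta(\gamma g)=\beta(\gamma g_0)\beta(g)$. Hence $Y_{\gamma g}\cong Y_g$ for all $g$.

*Proof of Theorem A.* Form $Q$ with two extra vertices $\infty$ and $\infty'$. Join $\infty$ to every vertex over $S\setminus J$. Join $\infty'$ by two edges to every other vertex, so that $Q$ is connected and non-Dynkin.

Take $Y=\mathsf S_\infty$. It is fixed by $A_J$, by (P1) and Lemma 3.1(3). At level $0$ we have $\lambda_s=0$ for $s\in J$, and $\lambda_s>0$ otherwise.

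The residue $\{g_0\}$ has $u=0$, and satisfies (8) vacuously. Also $\kappa_s(0)<0$ for $s\notin J$. So it is stationary, and by (5) every larger residue has larger height. Corollary 6.2 shows that $\mathcal M_J$ is aspherical.

If $\beta(\gamma g_0)=1$, then $\gamma$ preserves $\{g_0\}$. Hence $\gamma=1$. ∎

## 7. Faithfulness and flops

Now let $Q$ be an extended ADE diagram with vertex set $S$, and let $J\subsetneq S$. There is no unfolding and there are no extra vertices. The algebra $\Pi$ is a finite module over its complete local noetherian centre.

Let $\delta$ be the null root. Then $\Omega=L\cap\{\delta>0\}$, and the slice $\delta=1$ carries an affine simplicial arrangement $\mathcal H^{\rm aff}$. Dividing by $\delta$ identifies $\mathcal M_J$ with the product of $\mathbb C^n\setminus\mathcal H^{\rm aff}_{\mathbb C}$ and a half-plane.

The vertices of an alcove $C$ correspond to $S\setminus J_C$. Put $e_C=\sum_{s\notin J_C}e_s$ and $\Pi_C=e_C\Pi e_C$.

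Suppose that two algebras have their indecomposable projectives labelled by the vertices of two adjacent alcoves. A *mutation bimodule* between them is a tilting bimodule, of projective dimension one on each side, with the following property. On each side it is obtained from the algebra by replacing the projective at the vertex off the common wall by a nonprojective indecomposable, and it matches the remaining labels. We quote:

- **(Q1)** [IW, Part 2] If $C$ and $C'$ share a panel of type $T$, then $B_{CC'}=e_CI_{w_T}e_{C'}$ is a mutation bimodule for $\Pi_C$ and $\Pi_{C'}$.

Assign the equivalence $-\otimes^{\mathbf L}B_{CC'}$ to the edge $C\to C'$. Every edge path then gives an equivalence of derived categories.

**Proposition 7.1.** *If the equivalence assigned to a loop at $C_0$ fixes every simple $\Pi_{C_0}$-module, then the loop is null-homotopic.*

*Proof.* Write $e=e_{C_0}$. Choose $\star\in S\setminus J$, put $T=S\setminus\{\star\}$, and scale $\delta$ so that $\delta_\star=1$. Choose an integer $p$ larger than every $\delta_t$, and set

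$$Z=\mathsf S_\star\oplus\bigoplus_{t\in T\setminus J}\mathsf S_t^{\,p},\qquad Y=Z\otimes^{\mathbf L}_{e\Pi e}e\Pi.$$

The cohomology modules of $Y$ are finitely generated and are killed by the maximal ideal of the centre. So $Y\in\mathcal D^{\le0}$. By adjunction, $\mathbf R\!\operatorname{Hom}(Y,\mathsf S_j)=0$ for $j\in J$, so $Y$ is fixed by $A_J$. Also by adjunction, every $\mathsf S_t$ with $t\notin J$ is a quotient of $H^0(Y)$.

Let $g$ lie over $C$. By Lemma 3.1(3), the minimal projective resolution of $Y_g$ involves only summands of $e_C\Pi$. Therefore $Y_g\cong Y_ge_C\otimes^{\mathbf L}_{\Pi_C}e_C\Pi$. By (4), along an edge $g\to g'$ we get

$$Y_{g'}e_{C'}\cong Y_ge_C\otimes^{\mathbf L}_{\Pi_C}B_{CC'}.$$

Our loop fixes $Z$. So its class $\gamma$ satisfies $Y_{\gamma g_0}\cong Y$.

Let $R$ be the residue of type $T$ containing $g_0$, and work at level $0$. Then $u^R=\delta$, so every $\kappa_s(u^R)$ vanishes. By Lemma 4.1, $g_0$ has no lower cover in $X_0$, and hence it is the least element of $X_0\cap R$.

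For $x\in\Sigma_{g_0}$ and $t\in T\setminus J$ put $x_t=(x,\alpha_t)$. In Lemma 5.1, factor out the summands of $H^0(Y)$ that come from those $\mathsf S_t^{\,p}$ with $x_t<0$. This gives

$$f(x)\ge\sum_{x_t>0}(p-\delta_t)x_t+\sum_{x_t<0}\delta_t|x_t|>0\qquad(x\ne0).$$

By Proposition 5.3, $R$ is semistable, and so it is stationary.

In fact $f>0$ on $\Theta\setminus\{0\}$. Otherwise choose $g$ of least rank such that $f$ vanishes at a nonzero point $x\in\Sigma_g$. Then $g>g_0$. Take a lower cover $g^-\ge g_0$, and write $x=y+\tau n$ as in §5. By minimality, $\tau>0$. By Lemma 5.2, $f$ vanishes at $y$, and if $y=0$ it vanishes at $-n$. Either way it has a nonzero zero in $H^+\subseteq\Sigma_{g^-}$, a contradiction.

So every proper subresidue of $R$ has larger key. There is no larger residue, because $S$ is not spherical. By Corollary 6.2, $\gamma$ preserves $X_0\cap R$. It therefore fixes the least element $g_0$, and $\gamma=1$. ∎

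A flopping contraction as in §1 determines an extended ADE diagram $Q$ and a subset $J$, through a generic hyperplane section. We quote the following description from [HW] and [IW].

- **(Q2)** Each alcove $C$ carries a module-finite Cohen–Macaulay $\mathsf R$-algebra $\Lambda_C$. Adjacent alcoves carry mutation bimodules $\mathsf T_{CC'}$, which are torsion-free over $\mathsf R$. The category $\mathscr D$ is equivalent to the category of bounded complexes of $\Lambda_{C_0}$-modules with finite-length cohomology. For generic $z$ in the maximal ideal of $\mathsf R$, there is a label-preserving isomorphism $\Lambda_{C_0}/z\cong\Pi_{C_0}$.
- **(Q3)** These bimodules define a homomorphism $\pi_1(\mathbb C^n\setminus\mathcal H^{\rm aff}_{\mathbb C})\to\operatorname{Auteq}\mathscr D$. The space $\operatorname{Stab}^\circ_n\mathscr D$ is the connected regular covering with this monodromy.

We assign $-\otimes^{\mathbf L}\mathsf T_{CC'}$ to the edge $C\to C'$. The convention of [HW] uses $\mathbf R\!\operatorname{Hom}$ instead. The two differ by complex conjugation of the base, which does not affect faithfulness.

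*Proof of Theorem B.* The element $z$ is a nonzerodivisor on each $\Lambda_C$ and each $\mathsf T=\mathsf T_{CC'}$. So reduction modulo $z$ preserves the minimal projective resolutions of $\mathsf T$ and the fact that $\mathsf T$ generates. Moreover,

$$\mathbf R\!\operatorname{End}(\mathsf T/z)\cong\mathbf R\!\operatorname{End}(\mathsf T)\otimes^{\mathbf L}_{\mathsf R}\mathsf R/z.$$

Thus $\mathsf T/z$ is a mutation bimodule for $\Lambda_C/z$ and $\Lambda_{C'}/z$.

Suppose we are given a label-preserving isomorphism $\Lambda_C/z\cong\Pi_C$. An almost complete tilting module of projective dimension at most one has at most two complements [IR, §5]. Here one complement is the missing projective. So by (Q1), $\mathsf T/z\cong B_{CC'}$ as left modules, summand by summand. Taking endomorphism rings gives a label-preserving isomorphism $\Lambda_{C'}/z\cong\Pi_{C'}$, for which this is an isomorphism of bimodules. The same argument with right modules applies to an edge traversed backwards.

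Starting from (Q2), we obtain such identifications along any edge path. For a complex $Z$ of $\Lambda_C/z$-modules,

$$Z\otimes^{\mathbf L}_{\Lambda_C}\mathsf T\cong Z\otimes^{\mathbf L}_{\Lambda_C/z}\mathsf T/z.$$

So restriction of scalars intertwines the two equivalences assigned to the path.

Suppose a loop acts trivially on $\mathscr D$. Then it fixes every simple $\Lambda_{C_0}$-module. Restriction of scalars preserves cohomology and labels, so the loop also fixes every simple $\Pi_{C_0}$-module. By Proposition 7.1 it is null-homotopic. This proves faithfulness.

By (Q3), $\operatorname{Stab}^\circ_n\mathscr D$ is now the universal cover of $\mathbb C^n\setminus\mathcal H^{\rm aff}_{\mathbb C}$. It is contractible by Theorem A. ∎

## 8. Convexity and simpliciality alone do not suffice

One cannot replace $\Omega$ in Theorem A by an arbitrary convex union of chambers.

In type $D_4$, let $\alpha_0$ be the central simple root, and put $\gamma_k=\alpha_0+\alpha_k$ for $k=1,2,3$. The cone

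$$\Omega'=\{0<2\alpha_0<\gamma_1+\gamma_2+\gamma_3\}$$

is bounded by two root hyperplanes. So all its chambers are simplicial.

The complement of the three hyperplanes $\gamma_k=0$ in $\Omega'+iE^*$ is homotopy equivalent to $\{b\in(\mathbb C^*)^3:\operatorname{Re}\sum b_k>0\}$, and hence to the complement of three generic lines in $\mathbb C^2$. This has the homotopy type of the 2-skeleton of a 3-torus, so it carries an essential 2-sphere.

Let $x\ne0$ be a real vector killed by all three $\gamma_k$. No root other than the $\pm\gamma_k$ vanishes on $x$. Translating the sphere by a large multiple of $ix$ therefore moves it off all the other root hyperplanes, and it remains essential. So the complement of the $D_4$ arrangement over $\Omega'$ is not aspherical.
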